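# On Log-Concave Optimal Transport: A Dimension-Free Analysis of an Unrolled Sinkhorn Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that quadratic optimal transport between well-conditioned log-concave measures on $\mathbb R^d$ can be computed without the curse of dimensionality. The measures are accessed through the gradients of their log-densities, and $\kappa$ denotes their condition number. For the entropic problem with regularization $\eta$, balanced or unbalanced, we sample the destination of a given point with error of order $\varepsilon\sqrt d$ using $(2\kappa/\eta\varepsilon)^{O(\kappa\log(2\kappa/\eta))}$ gradient queries. Without regularization, we evaluate the Brenier map to the same accuracy in mean square using $\exp(O(\kappa\log^2(2\kappa/\varepsilon)))$ queries. Neither bound depends on $d$. For bounded $\kappa$ and absolute error, this gives polynomial time for entropic transport at fixed $\eta$ and quasi-polynomial time for the Brenier map. To our knowledge, all earlier end-to-end guarantees for this class are exponential in $d$. The proof rewrites the whole Sinkhorn recursion as one fixed-point equation on Wiener space, whose contraction factor $1-1/\kappa$ depends neither on the regularization nor on the dimension.

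## 1. Introduction

Optimal Transport (OT) asks for the cheapest coupling of two measures. Unbalanced Optimal Transport (UOT) replaces the marginal constraints by penalties (Liero et al., 2018). Both are usually solved by adding an entropic term and running the Sinkhorn algorithm (Cuturi, 2013; Chizat et al., 2018).

For measures with $n$ atoms, the complexity is well understood. Sinkhorn needs $\widetilde O(n^2/\varepsilon^2)$ operations for OT (Altschuler et al., 2017; Dvurechensky et al., 2018), and Pham et al. (2020) proved $\widetilde O(n^2/\varepsilon)$ for UOT. Gradient methods give other trade-offs (Nguyen et al., 2023; Genans, 2026), and flow algorithms reach $n^{2+o(1)}$ (Chen et al., 2022). However, a density on $\mathbb R^d$ must first be replaced by atoms, and $n$ then grows exponentially with $d$. Pham et al. close their paper by singling out this curse of dimensionality as a problem for future work.

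Known guarantees for densities retain the exponential dependence. Grid methods are efficient for fixed $d$ (Jacobs & Phillips, 2026). Estimators of transport maps have rates that degrade with $d$ (Hütter & Rigollet, 2021). Smoothness or entropic regularization improves the rate, but leaves constants that are exponential in the dimension or in the squared diameter (Genevay et al., 2019; Mena & Niles-Weed, 2019; Vacher et al., 2021; Rigollet & Stromme, 2022). See Andrade et al. (2026) for the sample complexity of entropic UOT. Efficient high-dimensional methods are available for special families, such as Gaussians (Janati et al., 2020) and product measures (Etesami et al., 2025).

Log-concave measures are the natural general class to consider, since they can be sampled in polynomial time (Dalalyan, 2017). Heat flow gives transport maps between them (Kim & Milman, 2012), but these maps are not optimal in general (Lavenant & Santambrogio, 2022). The closest earlier results show that Sinkhorn converges geometrically under log-concavity assumptions (Conforti et al., 2023; Chiarini et al., 2024; Chizat et al., 2026). They count exact iterations, each of which is a $d$-dimensional integral of the previous iterate. On the order of $1/\eta$ iterations are needed, so even two Monte Carlo samples per nested integral would cost $2^{\Omega(1/\eta)}$.

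**Our Contribution.** We give an algorithm whose number of gradient queries is independent of the dimension. For error $\varepsilon\sqrt d$ and centered measures, this number is

$$
\Big(\frac{2\kappa}{\eta\varepsilon}\Big)^{O(\kappa\log(2\kappa/\eta))}\quad\text{for entropic OT and UOT},\qquad
\exp\Big(O\big(\kappa\log^2\tfrac{2\kappa}{\varepsilon}\big)\Big)\quad\text{for the Brenier map}.
$$

Each query comes with $O(d)$ arithmetic operations, up to logarithmic factors in the number of queries. We also sample nearly optimal plans for unregularized UOT and estimate the Wasserstein distance.

The algorithm never represents a dual potential. We unroll the Sinkhorn equations into the Markov chain that alternates between the two conditionals of the optimal plan, and we drive this chain by one Brownian motion. Its trajectory then solves

$$Z=Z^\circ+\mathcal K\,G(Z).$$

Here $Z^\circ$ is an explicit Gaussian process, $\mathcal K$ is an explicit linear combination of conditional expectations, and $G$ applies the given gradients. The unknown potentials have disappeared. The right-hand side is a contraction, so the depth of the nesting drops from order $1/\eta$ to order $\kappa\log(\kappa/\eta\varepsilon)$.

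Several tools come from earlier work. We use the drift of Föllmer (1985), in the form studied by Lehec (2013), and covariance bounds for entropic potentials as in Chewi & Pooladian (2023). Our energy estimate is modeled on the monotonicity method for forward-backward equations (Peng & Wu, 1999). We solve the fixed-point equation by the multilevel Picard method (Giles, 2008; Hutzenthaler et al., 2020). Nested simulation whose depth depends on the accuracy instead of the horizon appears in optimal stopping (Goldberg & Chen, 2018). The new ingredients are the fixed-point equation and its contraction.

**Organization.** Section 2 sets up the problem. Section 3 states the algorithm and proves the two main theorems. Section 4 gives examples, and Section 5 discusses what remains open. The supplement contains the remaining proofs.

**Notation.** We write $|\cdot|$ for the Euclidean norm and $W_2$ for the quadratic Wasserstein distance. Absolutely continuous measures are identified with their densities, and $\mathrm{KL}(p\|r)=\int (p\log(p/r)-p+r)$. For a standard Brownian motion $B$ in $\mathbb R^d$, $\mathbb E_t$ denotes conditional expectation given $B$ on $[0,t]$. Constants in $O(\cdot)$ are absolute unless stated otherwise.

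## 2. Unbalanced Optimal Transport between Log-Concave Measures

Let $\mu_0=e^{-V_0}$ and $\mu_1=e^{-V_1}$ be finite measures on $\mathbb R^d$, and let $c(x,y)=\frac12|x-y|^2$. For a finite measure $\pi$ on $\mathbb R^d\times\mathbb R^d$ with marginals $\pi_0,\pi_1$, the UOT objective and its entropic version are

$$
f(\pi)=\int c\,d\pi+\tau\,\mathrm{KL}(\pi_0\|\mu_0)+\tau\,\mathrm{KL}(\pi_1\|\mu_1),\qquad
g(\pi)=f(\pi)+\eta\int\pi(\log\pi-1).
$$

We allow $\tau=\infty$, which is standard OT. In that case $\mu_0,\mu_1$ are probability measures and the penalties become the constraints $\pi_k=\mu_k$. The minimizer of $f$ is then induced by the Brenier map $T$, the gradient of a convex function that pushes $\mu_0$ to $\mu_1$.

For $\tau<\infty$, the mass of a plan separates from its shape, as in Lemma 4 of Pham et al. (2020). For a probability measure $\gamma$ and $m>0$,

$$
f(m\gamma)=m\,J(\gamma)+2\tau(m\log m-m)+\text{const},\qquad
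J(\gamma):=\int c\,d\gamma+\tau\sum_{k=0,1}\int\log\frac{\gamma_k}{\mu_k}\,d\gamma_k .
$$

Minimizing $f$ therefore amounts to minimizing $J$.

From now on, $\pi$ is the minimizer of $g$ and $\bar\pi$ is its normalization to mass one. Put $\theta=\tau/(\tau+\eta)$ and $\zeta=\theta\eta$, with $\theta=1$ when $\tau=\infty$. The number $\theta$ is the contraction factor in Theorem 1 of Pham et al. (2020). Indices of $V_k$, and of $F_k$ and $P_k$ below, are read modulo 2. By Lemma 1 below,

$$\pi(x,y)=\exp\big((\langle x,y\rangle-F_0(x)-F_1(y))/\eta\big),\tag{1}$$

where the potentials satisfy the Sinkhorn equations

$$
F_k(z)=\zeta\Big(V_k(z)+\frac{|z|^2}{2\tau}\Big)+\theta\,\mathcal LF_{k+1}(z),\qquad
\mathcal LF(z):=\eta\log\int e^{(\langle z,y\rangle-F(y))/\eta}\,dy.\tag{2}
$$

The two conditionals of $\pi$ are the kernels

$$P_k(dz\mid y)\propto e^{(\langle y,z\rangle-F_k(z))/\eta}\,dz .$$

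In particular, $P_1(\cdot\mid x)$ is the law of the destination of the mass at $x$.

**Definition 1.** Let $R^2=d+|\nabla V_0(0)|^2+|\nabla V_1(0)|^2$. A random vector $\widehat Y$ is an *$\varepsilon$-approximate destination* of $x$ if

$$W_2\big(\mathrm{Law}(\widehat Y),P_1(\cdot\mid x)\big)\le\varepsilon(R+|x|).$$

If both measures have their mode at the origin, then $R=\sqrt d$. For OT, one can translate each measure separately to arrange this.

## 3. Complexity Analysis of Approximating Log-Concave Optimal Transport

### 3.1. Notations and Assumptions

A *query* returns $\nabla V_0(z)$ or $\nabla V_1(z)$ at a chosen point $z$. Real arithmetic, elementary functions, rounding, and uniform or Gaussian draws have unit cost.

**Regularity Conditions:**

- **(A1)** $V_0,V_1$ are $C^2$ and $\alpha I\preceq\nabla^2V_k\preceq\beta I$, for known $\alpha\ge0$ and $\beta<\infty$ with $\alpha+1/\tau>0$.
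- **(A2)** $\alpha+1/\tau=1$ and $0<\eta\le1$.

The equality in (A2) only fixes the unit of length. In other units, replace $\eta$ by $\eta(\alpha+1/\tau)$. Note that $\alpha=0$ is allowed for UOT, because the penalty supplies the missing strong convexity.

**List of Quantities:**

$$
\kappa=\frac{\beta+1/\tau}{\alpha+1/\tau},\qquad \lambda=\frac{\kappa+1}2,\qquad
a=\text{the positive root of }\ a=\zeta\lambda+\frac\theta a,
$$

$$
w=\frac{\theta}{1+\zeta/2},\qquad q=\frac{\theta}{a\sqrt w},\qquad K=\frac{144}\eta,\qquad M=\lceil 8\kappa^3K^2\rceil,
$$

$$
\omega_{ij}=-\frac{\zeta\,(-\sqrt w)^{i}\,(aq)^{-j}}{a(1-q)^2},\qquad G_k(z)=\nabla V_k(z)+\frac z\tau-\lambda z,
$$

$$
Z_k^\circ(B)=a^{-k}x+\sqrt{\eta/a}\,\sum_{j=1}^ka^{j-k}(B_j-B_{j-1}).
$$

The map $G_k$ is $\frac{\kappa-1}{2}$-Lipschitz. We also have

$$
a\ge1,\qquad \tfrac13\le w\le1-\tfrac\eta5,\qquad q\le1-\tfrac\eta{12},\qquad |\omega_{ij}|\le K\,w^{(i-j)/2}.\tag{3}
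$$

To check (3), note that $\tau\ge1$ gives $\theta\ge\frac12$ and $\eta/2\le\zeta\le\eta$. The bounds on $w$ follow directly. Since $\zeta\lambda+\theta\ge\zeta/\tau+\theta=1$, we have $a\ge1$. Then $a^2=\theta+a\zeta\lambda\ge\theta(1+\zeta)$, so $q^2\le\frac{1+\zeta/2}{1+\zeta}\le1-\eta/6$. Finally, $(aq)^{-1}=\sqrt w/\theta\le w^{-1/2}$, which gives the last bound.

### 3.2. Unrolled Sinkhorn Algorithm

The procedure below takes a level $\ell\ge0$, an index $k\ge1$ and a Brownian path $B$. The source point $x$ is fixed throughout, and all random draws are independent.

> **Algorithm 1:** $\mathrm{UNROLLED\_SINKHORN}(\ell,k,B)$
>
> 1. Set $U\leftarrow Z_k^\circ(B)$.
> 2. For each $m=0,\dots,\ell-1$, repeat the following $M^{\ell-m}$ times:
>    - Draw $i,j\in\{0,1,\dots\}$, each taking the value $r$ with probability $(1-q)q^r$. If $j\ge k$, skip this repetition.
>    - Draw $t$ uniformly from $[k-j-1,\,k-j]$ and set $n\leftarrow k-j+i$.
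>    - Let $B'$ equal $B$ on $[0,t]$ and continue it with fresh Brownian increments.
>    - Set $\Delta\leftarrow G_n\big(\mathrm{UNROLLED\_SINKHORN}(m,n,B')\big)$.
>    - If $m\ge1$, set $\Delta\leftarrow\Delta-G_n\big(\mathrm{UNROLLED\_SINKHORN}(m-1,n,B')\big)$.
>    - Set $U\leftarrow U+M^{m-\ell}\,\omega_{ij}\,\Delta$.
> 3. Return $U$.

Let $\widehat Y_\ell$ be the output for $(\ell,1,B)$, where $B$ is a fresh Brownian motion.

**Theorem 1.** *Under (A1-A2), for every $\tau\in[1,\infty]$, $x\in\mathbb R^d$ and $\ell\ge0$,*

$$
W_2\big(\mathrm{Law}(\widehat Y_\ell),P_1(\cdot\mid x)\big)\le\frac{18\kappa}{\sqrt\eta}\,e^{-\ell/(4\kappa)}\,(R+|x|).
$$

**Remark 1.** One Sinkhorn iteration contracts by $1-\Theta(\eta)$, already for Gaussian marginals. One level of Algorithm 1 contracts by $1-\Theta(1/\kappa)$, uniformly in $\eta$, $\tau$ and $d$.

**Corollary 1.** *Under (A1-A2), for $0<\varepsilon\le1$, an $\varepsilon$-approximate destination of any point can be computed with at most*

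$$N=\Big(\frac{2\kappa}{\eta\varepsilon}\Big)^{O(\kappa\log(2\kappa/\eta))}$$

*queries and $O(dN\log^2N)$ further operations.*

*Proof.* Take $\ell=\lceil4\kappa\log(18\kappa/(\varepsilon\sqrt\eta))\rceil$. Let $N_\ell$ be the largest possible number of calls in a run at level $\ell$. Then $N_0=1$ and $N_\ell\le1+2\sum_{m<\ell}M^{\ell-m}N_m$, so $N_\ell\le(4M)^\ell=:N$ by induction. Each call leads to at most one query.

It remains to store the paths. They are used only through $Z_k^\circ=a^{-k}(x+\sqrt{\eta/a}\,S_k)$, where $S_t=\int_0^ta^{\lceil s\rceil}dB_s$ is a Brownian motion with an explicit deterministic clock. Every path in the recursion consists of at most $\ell+1$ pieces of independent copies of $S$. We sample each copy only at the requested times, conditionally on the values already drawn, which we keep in a search tree. This is exact and costs $O(\ell(d+\log N))$ per call. ∎

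**Theorem 2.** *Assume (A1-A2) with $\tau=\infty$, and let $0<\varepsilon\le1$. Put $\eta=\varepsilon^2/(8\sqrt\kappa)$. Given $X\sim\mu_0$, let $\widehat Y$ be an $(\varepsilon/6)$-approximate destination of $X$. Then*

$$\mathbb E\,|\widehat Y-T(X)|^2\le\varepsilon^2R^2 .$$

*Hence the Brenier map can be evaluated to this accuracy with $\exp(O(\kappa\log^2(2\kappa/\varepsilon)))$ queries.*

The next theorem concerns whole plans and optimal values.

**Theorem 3.** *Assume (A1-A2) with $\alpha>0$, and let $0<\varepsilon\le1$.*

*(a) A pair whose law is within $\varepsilon R$ of $\bar\pi$ in $W_2$ can be drawn with $(2\kappa/\alpha\eta\varepsilon)^{O(\kappa\log(2\kappa/\eta))}$ queries.*

*(b) If $\tau<\infty$, then*

$$J(\bar\pi)\le\inf J+\eta R^2\big(\tau\kappa+\log(\kappa/\eta)+14\alpha^{-2}\big).$$

*Hence $\exp(O(\kappa\log^2(2\kappa\tau/\alpha\varepsilon)))$ queries suffice to sample, within $\varepsilon R$ in $W_2$, from a plan that is $\varepsilon R^2$-optimal for the unregularized objective $J$.*

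*(c) If $\tau=\infty$, then $W_2^2(\mu_0,\mu_1)$ can be estimated with expected absolute error $\varepsilon R^2$ using $\exp(O(\kappa\log^2(2\kappa/\varepsilon)))$ queries.*

**Remark 2.** Suppose that $\kappa=O(1)$ and $R^2=O(d)$. Replacing $\varepsilon$ by $\varepsilon/\mathrm{poly}(d)$ makes the errors absolute. The running time becomes $\mathrm{poly}(d/\varepsilon)$ in Corollary 1 for fixed $\eta$ and $|x|=O(\sqrt d)$. It becomes $(d/\varepsilon)^{O(\log(d/\varepsilon))}$ in Theorem 2 and Theorem 3(c).

### 3.3. Proof of Theorem 1

We begin with two standard facts, whose proofs are in the supplement.

**Lemma 1.** *Under (A1-A2), $g$ has a unique minimizer. It has the form (1), where $F_0,F_1$ are $C^2$, satisfy (2), and obey $\zeta I\preceq\nabla^2F_k\preceq(\zeta\kappa+1/\zeta)I$.*

**Lemma 2 (Föllmer).** *Let $s>0$, and let $H$ be $C^2$ with $(c_0-1/s)I\preceq\nabla^2H\preceq C_0I$ for some $c_0,C_0>0$. There is a measurable function $Z$ of $z_0\in\mathbb R^d$ and of $B$ on $[0,1]$ that has density proportional to $e^{-H(z)-|z-z_0|^2/2s}$ and satisfies*

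$$Z=z_0+\sqrt s\,B_1-s\int_0^1\mathbb E_t[\nabla H(Z)]\,dt .$$

The function $\mathcal LF_{k+1}$ is convex, and its gradient at $z$ is the mean of $P_{k+1}(\cdot\mid z)$. Differentiating (2) gives

$$\nabla F_k(z)=\zeta\big(\lambda z+G_k(z)\big)+\theta\int y\,P_{k+1}(dy\mid z).\tag{4}$$

For $Z\sim P_k(\cdot\mid y)$ and any fixed $z$, integration by parts gives

$$\mathbb E\langle\nabla F_k(Z)-y,\,Z-z\rangle=\eta d.\tag{5}$$

Call a sequence $h=(h_k)_{k\ge1}$ of random vectors *adapted* if $h_k$ is a function of $B$ on $[0,k]$. Let $\mathcal H$ be the Hilbert space of adapted sequences with

$$\|h\|^2:=\sum_{k\ge1}w^k\,\mathbb E|h_k|^2<\infty .$$

We use the same norm for sequences that also depend on auxiliary randomness. Define

$$
(\mathcal Kh)_k=-\frac\zeta a\sum_{j=0}^{k-1}\sum_{i\ge0}a^{-j}\Big(-\frac\theta a\Big)^i\int_{k-j-1}^{k-j}\mathbb E_t[h_{k-j+i}]\,dt .
$$

For $h\in\mathcal H$, the series converges in $L^2$ because $\theta/a=q\sqrt w$ and $q<1$. Put $Q_k=\zeta\sum_{i\ge0}(-\theta/a)^i\,\mathbb E_kh_{k+i}$. Then $D=\mathcal Kh$, with $D_0=0$, satisfies

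$$
aD_k=D_{k-1}-\int_{k-1}^k\mathbb E_tQ_k\,dt,\qquad Q_k=\zeta h_k-\frac\theta a\,\mathbb E_kQ_{k+1}.\tag{6}
$$

The first lemma shows that the repetitions in Algorithm 1 estimate $\mathcal K$.

**Lemma 3.** *Let $h_k=h_k(B,\xi)$ depend on $B$ on $[0,k]$ and on independent randomness $\xi$, with $\|h\|<\infty$. With $i,j,t,B'$ drawn as in Algorithm 1, put*

$$(\widehat{\mathcal K}h)_k=\mathbf 1_{\{j<k\}}\,\omega_{ij}\,h_{k-j+i}(B',\xi).$$

*Then $\|\widehat{\mathcal K}h\|\le K\|h\|$ and $\mathbb E[\widehat{\mathcal K}h\mid B]=\mathcal K\,\mathbb E[h\mid B]$. In particular, $\mathcal K$ is bounded on $\mathcal H$.*

*Proof.* Given $i,j,t$, the path $B'$ is a Brownian motion. By (3), for fixed $i$ and $j$,

$$\sum_{k>j}w^k\omega_{ij}^2\,\mathbb E|h_{k-j+i}|^2\le K^2\sum_{k>j}w^{k-j+i}\,\mathbb E|h_{k-j+i}|^2\le K^2\|h\|^2 .$$

Averaging over $i,j$ gives the norm bound. Averaging $h_n(B',\xi)$ over $\xi$ and the fresh increments gives $\mathbb E_th_n$. The formula for the mean now follows from $(1-q)^2q^{i+j}\omega_{ij}=-\frac\zeta a\,a^{-j}(-\theta/a)^i$. ∎

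The bound $K$ is of order $1/\eta$. The true norm of $\mathcal K$ is much smaller, because of the alternating signs. The next lemma captures this cancellation.

**Lemma 4.** *Let $D,Q,h$ be adapted, square-integrable at each index, and satisfy (6), with $D_0$ deterministic. Put $c_k=\mathbb E\langle D_{k-1},D_k\rangle$. Then*

$$\zeta\,\mathbb E\langle h_k+\lambda D_k,D_k\rangle\le c_k-\theta c_{k+1}.\tag{7}$$

*Consequently, $\|\mathcal Kh\|\le\frac2\kappa\|h\|$ for all $h\in\mathcal H$.*

*Proof.* Write $\bar Q_k=\int_{k-1}^k\mathbb E_tQ_k\,dt$. The first equation in (6), at index $k+1$, gives $\mathbb E_kQ_{k+1}=D_k-a\,\mathbb E_kD_{k+1}$. Insert this into the second equation, and use $\bar Q_k=D_{k-1}-aD_k$ and $a-\theta/a=\zeta\lambda$. We obtain

$$\zeta(h_k+\lambda D_k)=(Q_k-\bar Q_k)+D_{k-1}-\theta\,\mathbb E_kD_{k+1}.$$

Now pair both sides with $D_k$. Since $\mathbb E_{k-1}[Q_k-\bar Q_k]=0$, the first term on the right contributes

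$$
\mathbb E\langle Q_k-\bar Q_k,D_k\rangle=-\frac1a\,\mathbb E\langle Q_k-\bar Q_k,\bar Q_k\rangle
=-\frac1a\Big(\int_{k-1}^k\mathbb E|\mathbb E_tQ_k|^2dt-\mathbb E|\bar Q_k|^2\Big).
$$

This is nonpositive by Jensen's inequality, which proves (7).

Next let $D=\mathcal Kh$, which lies in $\mathcal H$ by Lemma 3. Here $c_1=0$, and $\sum_kw^k|c_k|\le\|D\|^2$ by Cauchy–Schwarz. Multiplying (7) by $w^k$ and summing yields

$$\zeta\langle h,D\rangle_{\mathcal H}+\zeta\lambda\|D\|^2\le\Big(1-\frac\theta w\Big)\sum_{k\ge2}w^kc_k\le\frac\zeta2\|D\|^2 .$$

Since $\lambda-\frac12=\frac\kappa2$, we conclude that $\frac\kappa2\|D\|^2\le\|h\|\,\|D\|$. ∎

We now remove the potentials from the Sinkhorn equations. For a sequence $Z$, write $G(Z)=(G_k(Z_k))_{k\ge1}$.

**Lemma 5.** *There is an adapted sequence $Z\in\mathcal H$, with $Z_0=x$, such that $Z_k$ has law $P_k(\cdot\mid Z_{k-1})$ given $B$ on $[0,k-1]$, and*

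$$Z=Z^\circ+\mathcal K\,G(Z).\tag{8}$$

*Proof.* On the interval $[k-1,k]$, apply Lemma 2 with $s=\eta/a$, $z_0=Z_{k-1}/a$ and $H(z)=(F_k(z)-a|z|^2/2)/\eta$. Its hypothesis holds by Lemma 1, and the resulting law is $P_k(\cdot\mid Z_{k-1})$. With $Q_k=\nabla F_k(Z_k)-aZ_k$, we get

$$aZ_k=Z_{k-1}+\sqrt{a\eta}\,(B_k-B_{k-1})-\int_{k-1}^k\mathbb E_tQ_k\,dt.\tag{9}$$

In particular, $a\,\mathbb E_kZ_{k+1}=Z_k-\mathbb E_kQ_{k+1}$. Substituting this in (4) and using $a=\zeta\lambda+\theta/a$ gives

$$Q_k=\zeta\,G_k(Z_k)-\frac\theta a\,\mathbb E_kQ_{k+1}.\tag{10}$$

We check that $Z\in\mathcal H$. Let $s_k=\mathbb E|Z_k|^2$ and $b_k=\mathbb E\langle Z_{k-1},Z_k\rangle$. These are finite, since $P_k(\cdot\mid y)$ has bounded covariance and a mean that is Lipschitz in $y$. The map $z\mapsto\lambda z+G_k(z)$ is the gradient of a $1$-strongly convex function, so $\langle\lambda z+G_k(z),z\rangle\ge(|z|^2-R^2)/2$. Equations (4) and (5) therefore give

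$$\tfrac\zeta2s_k\le\eta d+\tfrac\zeta2R^2+b_k-\theta b_{k+1}.$$

Convexity of $\mathcal LF_{n+1}$ gives $b_{n+1}\ge-|\nabla\mathcal LF_{n+1}(0)|\sqrt{s_n}$. Multiplying the display by $\theta^k$ and summing over $k\le n$, we find

$$\theta^ns_n\le C\big(n+\sqrt{\theta^ns_n}\big),$$

with $C$ independent of $n$. Hence $\theta^ns_n$ grows at most linearly. Since $w<\theta$, we have $Z\in\mathcal H$, and so $Q\in\mathcal H$ and $G(Z)\in\mathcal H$.

We may now iterate (10). The remainder after $i$ steps has $L^2$ norm at most $q^iw^{-k/2}\|Q\|$, which tends to zero. Thus $Q_k=\zeta\sum_{i\ge0}(-\theta/a)^i\,\mathbb E_kG_{k+i}(Z_{k+i})$. Solving the recursion (9) gives (8). ∎

**Proof of Theorem 1.** Let $\rho=1-1/\kappa$. By Lemma 4, the map $\mathcal K\circ G$ is $\rho$-Lipschitz on $\mathcal H$. Put $A=\frac2\kappa\|G(Z)\|$. By (8), $\|Z-Z^\circ\|\le A$. Hence $A\le\frac2\kappa\|G(0)\|+\rho(\|Z^\circ\|+A)$, so that $A\le2\|G(0)\|+\kappa\|Z^\circ\|$.

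Since $a\ge1$, we have $\mathbb E|Z_k^\circ|^2\le|x|^2+k\eta d$. By (3), $\|Z^\circ\|\le5(R+|x|)/\sqrt\eta$ and $\|G(0)\|\le R\sqrt{5/\eta}$. Therefore

$$A\le10\kappa(R+|x|)/\sqrt\eta .\tag{11}$$

Let $U^\ell_k$ be the output of Algorithm 1 on $(\ell,k,B)$. It depends only on $B$ on $[0,k]$ and on independent randomness. Put $e_\ell=\|U^\ell-Z\|$ and $e_{-1}=A$, and let $\sigma^2=1-\frac1{2\kappa}$. We prove by induction that

$$e_\ell\le A\sigma^\ell.\tag{12}$$

This holds for $\ell=-1$, and for $\ell=0$ because $U^0=Z^\circ$. Let $\ell\ge1$.

*Bias.* By Lemma 3, the conditional means of the terms indexed by $m$ telescope:

$$\mathbb E[U^\ell\mid B]=Z^\circ+\mathcal K\,\mathbb E[G(U^{\ell-1})\mid B].$$

By (8), Lemma 4 and Jensen's inequality, $\|\mathbb E[U^\ell\mid B]-Z\|\le\rho\,e_{\ell-1}$.

*Variance.* Set $G(U^{-1})=0$. Comparing both terms with $G(Z)$ gives

$$\|G(U^m)-G(U^{m-1})\|\le\tfrac\kappa2(e_m+e_{m-1})\qquad(0\le m<\ell).$$

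The repetitions are independent given $B$. Lemma 3 thus gives

$$\big\|U^\ell-\mathbb E[U^\ell\mid B]\big\|^2\le\frac{K^2\kappa^2}4\sum_{m=0}^{\ell-1}M^{m-\ell}(e_m+e_{m-1})^2 .$$

Since $Z$ is a function of $B$, the squared bias and the variance add up to $e_\ell^2$. Using the induction hypothesis and $\sigma^2\ge\frac12$, we obtain

$$
e_\ell^2\le A^2\sigma^{2\ell-2}\Big(\rho^2+K^2\kappa^2\sum_{r\ge1}(M\sigma^2)^{-r}\Big)
\le A^2\sigma^{2\ell-2}\Big(1-\frac1\kappa+\frac{4K^2\kappa^2}M\Big)\le A^2\sigma^{2\ell}.
$$

This proves (12). Finally, $Z_1\sim P_1(\cdot\mid x)$ and $\mathbb E|U_1^\ell-Z_1|^2\le e_\ell^2/w\le3e_\ell^2$. The theorem follows from (11), (12) and $\sigma^\ell\le e^{-\ell/(4\kappa)}$. ∎

### 3.4. Proof of Theorem 2

We use the contraction theorem of Caffarelli (2000). It states that if $\nabla^2V_0\preceq\kappa I$ and $\nabla^2V_1\succeq I$, then the Brenier map $T=\nabla\varphi$ is $\sqrt\kappa$-Lipschitz. By symmetry, so is $T^{-1}=\nabla\varphi^*$, where $\varphi^*$ is the convex conjugate of $\varphi$.

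**Lemma 6.** *Let $\tau=\infty$ and $(X,Y)\sim\pi$. Then*

$$0\le\mathbb E|X-Y|^2-W_2^2(\mu_0,\mu_1)\le2\eta d,\qquad\mathbb E|Y-T(X)|^2\le2\sqrt\kappa\,\eta d .$$

*Proof.* Let $X^*=T^{-1}(Y)$, which has law $\mu_0$. Put

$$\Gamma=\mathbb E\langle Y,X^*-X\rangle=\tfrac12\big(\mathbb E|X-Y|^2-W_2^2(\mu_0,\mu_1)\big)\ge0 .$$

Apply (5) conditionally on $Y$, with $z=X^*$. By convexity of $F_0$,

$$\Gamma=\eta d-\mathbb E\langle\nabla F_0(X),X-X^*\rangle\le\eta d-\mathbb E[F_0(X)-F_0(X^*)]=\eta d .$$

Next, $\varphi(X^*)+\varphi^*(Y)=\langle X^*,Y\rangle$ and $\mathbb E\varphi(X^*)=\mathbb E\varphi(X)$. Hence

$$\Gamma=\mathbb E[\varphi(X)+\varphi^*(Y)-\langle X,Y\rangle].$$

Because $\nabla\varphi$ is $\sqrt\kappa$-Lipschitz, the integrand is at least $|Y-T(X)|^2/(2\sqrt\kappa)$. ∎

**Proof of Theorem 2.** Integration by parts and strong convexity give

$$d=\mathbb E\langle\nabla V_0(X),X\rangle\ge\mathbb E|X|^2-|\nabla V_0(0)|\,\mathbb E|X| .$$

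So $(\mathbb E|X|^2)^{1/2}\le2R$. Given $X$, couple $\widehat Y$ optimally with $Y\sim P_1(\cdot\mid X)$. Then $(X,Y)\sim\pi$, and $(\mathbb E|\widehat Y-Y|^2)^{1/2}\le\frac\varepsilon6\cdot3R=\varepsilon R/2$. Lemma 6 and the choice of $\eta$ give $(\mathbb E|Y-T(X)|^2)^{1/2}\le\varepsilon R/2$. The error bound follows from the triangle inequality, and the query bound from Corollary 1. ∎

## 4. Examples

**Gaussian data.** Let $\mu_0=\mu_1=\mathcal N(0,I)$ and $\tau=\infty$. Then $\kappa=1$ and $G=0$, so Algorithm 1 returns $x/a+\sqrt{\eta/a}\,B_1$, where $a^{-2}+\eta/a=1$. This is the exact entropic kernel (Janati et al., 2020).

Discretization is exponentially expensive even here. By the Gaussian rate-distortion bound, an output restricted to $n$ fixed atoms has mean squared distance at least $d\,n^{-2/d}$ from $T(X)=X$. Error $\varepsilon\sqrt d$ therefore requires $n\ge\varepsilon^{-d}$ atoms.

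**Posterior distributions.** Consider two logistic-regression posteriors with a standard Gaussian prior and design matrices of operator norm at most $b$. They satisfy (A1) with $\alpha=1$ and $\beta=1+b^2/4$. In general they are neither Gaussian nor product measures. For bounded $b$, Theorem 2 evaluates the Brenier map between them in quasi-polynomial time.

## 5. Discussion

For well-conditioned log-concave measures, the dimension is not an obstacle to computing balanced or unbalanced transport. The result is a complexity bound: its constants are large, and we do not claim that Algorithm 1 is practical as stated.

Three questions remain open. First, our bound for the Brenier map is quasi-polynomial, and we do not know whether a polynomial bound holds. The loss comes from the factor $K$ in Lemma 3, which is paid at every level. Second, our bounds are exponential in $\kappa$, whereas sampling is polynomial in $\kappa$. We have no lower bound showing that this gap is necessary. Third, the proof uses the convexity of the Sinkhorn potentials, and we do not know an analogue for barycenters or multi-marginal problems.

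---

# Supplement

## 6. Proofs of Remaining Results

We use the Brascamp–Lieb and Cramér–Rao inequalities in the following form. If $\nabla^2\Phi\succeq c_0I$ with $c_0>0$, then the density proportional to $e^{-\Phi}$ has covariance at most $I/c_0$. If also $\nabla^2\Phi\preceq C_0I$, then its covariance is at least $I/C_0$.

### 6.1. Proof of Lemma 1

For $\tau=\infty$, the existence and uniqueness of a minimizer of the form (1), with finite measurable $F_0,F_1$, is classical for marginals with finite second moments (Nutz, 2021). The marginal constraints are then (2), almost everywhere.

Let $\tau<\infty$. Put $r(x,y)=e^{-c(x,y)/\eta-V_0(x)/2-V_1(y)/2}$ and $\mu_k'=e^{-(1-\eta/2\tau)V_k}$. These measures are finite, because a convex $V_k$ with $e^{-V_k}$ integrable grows at least linearly. Up to an additive constant,

$$g(\pi)=\eta\,\mathrm{KL}(\pi\|r)+\tau\,\mathrm{KL}(\pi_0\|\mu_0')+\tau\,\mathrm{KL}(\pi_1\|\mu_1'),$$

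and we take this as the meaning of $g$ when the original integrals are indeterminate. This functional is strictly convex and weakly lower semicontinuous on $L^1$, and its sublevel sets are weakly compact. So it has a unique minimizer $\pi$.

Suppose that $\pi$ vanishes on a bounded set $E$ of positive volume. Adding $t\mathbf 1_E$ changes the first term by $\eta\,\mathrm{vol}(E)\,t\log t$ plus a term linear in $t$. By convexity, it increases the other terms by at most a constant times $t$. This contradicts minimality for small $t$, so $\pi>0$ almost everywhere.

Differentiating $g(\pi(1+t\chi))$ at $t=0$, for bounded $\chi$, now gives

$$\eta\log\pi+c+\tau\log(\pi_0/\mu_0)+\tau\log(\pi_1/\mu_1)=0\quad\text{almost everywhere}.$$

This is (1) with $F_k(z)=|z|^2/2+\tau\log(\pi_k(z)/\mu_k(z))$. Substituting $\pi_k=e^{(\mathcal LF_{k+1}-F_k)/\eta}$ gives (2) almost everywhere.

In both cases, $\mathcal LF_{k+1}$ is convex and finite almost everywhere. It is therefore finite everywhere, and smooth because it is a log-Laplace transform. Redefine $F_k$ on a null set so that (2) holds everywhere. Then $\nabla^2F_k\succeq\zeta I$. The Hessian of $\mathcal LF_{k+1}$ at $z$ is the covariance of $P_{k+1}(\cdot\mid z)$ divided by $\eta$, so it is at most $I/\zeta$. The upper bound on $\nabla^2F_k$ now follows from (2). ∎

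### 6.2. Proof of Lemma 2

We may assume $c_0\le1/s$. For $0\le t<1$, put $u=s(1-t)$ and $\psi_t(z)=\log\mathbb E\,e^{-H(z+\sqrt u\,\xi)}$, where $\xi$ is standard Gaussian. Let $p_{t,z}$ be the density proportional to $e^{-H(y)-|y-z|^2/2u}$. Then

$$\nabla\psi_t(z)=-\int\nabla H\,dp_{t,z},\qquad\nabla^2\psi_t(z)=u^{-2}\,\mathrm{Cov}(p_{t,z})-u^{-1}I .$$

The covariance inequalities give $-C_0I\preceq\nabla^2\psi_t\preceq(s^2c_0)^{-1}I$. Hence the equation

$$dX_t=\sqrt s\,dB_t+s\nabla\psi_t(X_t)\,dt,\qquad X_0=z_0,$$

has a unique strong solution on $[0,1]$, jointly measurable in $(z_0,B)$. It is the Doob transform of $z_0+\sqrt sB$ by the terminal weight $e^{-H}$. So $X_1$ has conditional law $p_{t,X_t}$ given the past up to time $t$. In particular, $Z=X_1$ has the required law, and $\nabla\psi_t(X_t)=-\mathbb E_t[\nabla H(Z)]$. ∎

### 6.3. Proof of Theorem 3

Put $\Lambda=1/(\zeta\alpha)\ge1$. Write $\|p\|_2$ for the square root of the second moment of a probability measure $p$.

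**Moments.** Let $(X,Y)\sim\bar\pi$. Its second moments are finite. For $\tau=\infty$ this is clear, and otherwise its marginals have finite relative entropy with respect to strongly log-concave measures. By (4) and (5),

$$\zeta\,\mathbb E\langle\nabla V_0(X),X\rangle+(1-\theta)\,\mathbb E\langle X-Y,X\rangle=\eta d .$$

Adding the symmetric identity gives $\alpha\|\bar\pi\|_2^2\le R\|\bar\pi\|_2+4d$. Hence

$$\|\bar\pi\|_2\le3R/\alpha\le3\Lambda R.\tag{13}$$

**Stability.** Let $Z,Z'$ be the chains of Lemma 5 started at $x,x'$ and driven by the same $B$. Put $D=Z-Z'$ and $s_k=\mathbb E|D_k|^2$. By (9) and (10), the differences satisfy (6) with $h=G(Z)-G(Z')$. Strong convexity and (7) give $\zeta s_k\le c_k-\theta c_{k+1}$. Also $c_{k+1}\ge0$, because $\mathcal LF_{k+1}$ is convex. Summing over $k\le n$ and using $c_k\le(s_{k-1}+s_k)/2$, we get

$$\zeta\sum_{k=1}^ns_k\le c_1+(1-\theta)\sum_{k=1}^ns_k .$$

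Since $\zeta-(1-\theta)=\zeta\alpha$ and $c_1\le|x-x'|\sqrt{s_1}$, it follows that

$$\sum_{k\ge1}\mathbb E|Z_k-Z_k'|^2\le\Lambda^2|x-x'|^2.\tag{14}$$

The same holds with $\mu_0$ and $\mu_1$ exchanged. Thus every composition of consecutive kernels $P_k$ is $\Lambda$-Lipschitz for $W_2$.

**Part (a).** Let $n=\lceil(24\Lambda^3/\varepsilon)^2\rceil$ and $\delta=\varepsilon/(128n\Lambda^4)$. Set $\widehat Z_0=0$. Let $\widehat Z_j$ be a $\delta$-approximate destination of $\widehat Z_{j-1}$, with the two measures exchanged when $j$ is even. Return $(\widehat Z_k,\widehat Z_{k+1})$, where $k$ is uniform in $\{2,4,\dots,2n\}$.

Let $\hat p_j$ be the law of $\widehat Z_j$, and let $p_j$ be the law of the exact chain started at $0$. The chain started from $\bar\pi_0$ alternates between $\bar\pi_0$ and $\bar\pi_1$. Comparing with it through (13) and (14) gives

$$\|p_j\|_2\le6\Lambda^2R,\qquad\frac1n\sum_{j=1}^nW_2^2(p_{2j},\bar\pi_0)\le\frac{9\Lambda^4R^2}n\le\Big(\frac{\varepsilon R}{8\Lambda}\Big)^2 .$$

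Put $\epsilon_j=W_2(\hat p_j,p_j)$. Replacing the approximate steps by exact ones, one at a time, gives

$$\epsilon_j\le\Lambda\delta\sum_{i<j}(R+\|\hat p_i\|_2)\le\Lambda\delta\sum_{i<j}(7\Lambda^2R+\epsilon_i).$$

By induction, $\epsilon_j\le16n\Lambda^3\delta R=\varepsilon R/(8\Lambda)$ for all $j\le2n$. By convexity of $W_2^2$, the law of $\widehat Z_k$ is then within $\varepsilon R/(4\Lambda)$ of $\bar\pi_0$. After the last step, the returned pair is within

$$(1+\Lambda)\frac{\varepsilon R}{4\Lambda}+8\Lambda^2\delta R\le\varepsilon R$$

of $\bar\pi$. The query bound follows from Corollary 1, since $n$ and $1/\delta$ are polynomial in $2/(\alpha\eta\varepsilon)$.

**Part (b).** Multiplying $\mu_k$ by a constant shifts $J$ by a constant and leaves $\bar\pi$ unchanged. So assume that both $\mu_k$ are probability measures. The three terms of $J$ are then nonnegative.

Write $\mathrm{Ent}$ for differential entropy. Restricting $g$ to measures with the mass of $\pi$ shows that $\bar\pi$ minimizes $J-\eta\,\mathrm{Ent}$ among probability measures. Integration by parts, as in (13), gives $\|\mu_0\otimes\mu_1\|_2\le3R/\alpha$. Hence $J_0:=J(\mu_0\otimes\mu_1)\le9R^2/\alpha^2$.

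Take any $(X,Y)\sim\gamma$ with $J(\gamma)\le J_0$. Let $\gamma'$ be the law of $(X,Y+\sqrt\eta\,\xi)$, with $\xi$ an independent standard Gaussian. Convolution increases entropy and $\nabla^2V_1\preceq\kappa I$, so

$$J(\gamma')\le J(\gamma)+\tfrac{\eta d}2(1+\tau\kappa).$$

We have $\mathrm{KL}(\gamma_0\|\mu_0)\le J_0$, and the density of $\mu_0$ is at most $(\kappa/2\pi)^{d/2}$. Therefore

$$\mathrm{Ent}(\gamma')\ge\mathrm{Ent}(\gamma_0)+\tfrac d2\log(2\pi e\eta)\ge-J_0+\tfrac d2\log\frac{4\pi^2e\eta}\kappa .$$

Comparison with the standard Gaussian on $\mathbb R^{2d}$ gives $\mathrm{Ent}(\bar\pi)\le d\log(2\pi)+\frac12\|\bar\pi\|_2^2$. Combining these bounds,

$$
J(\bar\pi)\le J(\gamma')+\eta\big(\mathrm{Ent}(\bar\pi)-\mathrm{Ent}(\gamma')\big)
\le J(\gamma)+\frac{\eta d}2\Big(\tau\kappa+\log\frac\kappa\eta\Big)+\frac{14\eta R^2}{\alpha^2}.
$$

Taking the infimum over $\gamma$ proves the inequality. For the query bound, choose $\eta$ to be a sufficiently large fixed power of $\alpha\varepsilon/(2\kappa\tau)$ and apply part (a).

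**Part (c).** Here $\alpha=1$. Let $\delta$ be a sufficiently small absolute multiple of $\varepsilon$, and take $\eta=\delta$. Draw $\lceil\delta^{-2}\rceil$ independent pairs $(\widehat X,\widehat Y)$ from part (a) with accuracy $\delta$, and return the average of $|\widehat X-\widehat Y|^2$.

Couple each pair optimally with $(X,Y)\sim\pi$. By (13) and Cauchy–Schwarz,

$$\mathbb E\big||\widehat X-\widehat Y|^2-|X-Y|^2\big|=O(\delta R^2).$$

The Poincaré inequality for the $1$-strongly log-concave marginals gives $\mathbb E|X-Y|^4=O(R^4)$. So the average of the exact values has standard deviation $O(\delta R^2)$. By Lemma 6, its bias is at most $2\delta d$. The total expected error is thus $O(\delta R^2)\le\varepsilon R^2$, and the query bound follows from part (a). ∎
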